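\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{say}[thm]{}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\c}[0]{{\mathbb C}}
\renewcommand{\o}[0]{{\mathcal O}}
\newcommand{\z}[0]{{\mathbb Z}}
\newcommand{\p}[0]{{\mathbb P}}
\newcommand{\G}[0]{{\mathsf G}}
\newcommand{\g}[0]{{\mathfrak g}}
\newcommand{\qtq}[1]{\quad\mbox{#1}\quad}
\newcommand{\rank}[0]{\operatorname{rank}}
\newcommand{\pic}[0]{\operatorname{Pic}}
\newcommand{\ch}[0]{\operatorname{ch}}
\newcommand{\hol}[0]{\operatorname{Hol}}
\newcommand{\shom}[0]{{\mathcal H}om}
\newcommand{\send}[0]{{\mathcal E}nd}

\begin{document}

\title{A converse to the restriction theorem for stable bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

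\maketitle

Let $X$ be a smooth, complex, projective variety of dimension $n$,
$H$ a very ample divisor and $D\in |mH|$ a smooth member.
Restriction theorems, starting with \cite{meh-ram}, turn stable sheaves
on $X$ into stable sheaves on $D$ once $m$ is large.
Balaji and Koll\'ar \cite{bk-rest} ask how large $m$ has to be, and
when the holonomy group is preserved as well.
Holonomy groups generalize the monodromy groups of flat bundles, so these
results are analogs of one half of the Lefschetz theorem, the surjectivity of
$\pi_1(D)\to\pi_1(X)$. The other half says that this map is an isomorphism
for $n\geq 3$, hence every flat bundle on $D$ comes from $X$.
We prove this second half for stable sheaves whose Chern classes need not
vanish.

To compare sheaves on different subvarieties, we divide their
invariants by the degree.
For a torsion free sheaf $G$ of rank $r$ on a smooth, $k$-dimensional
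subvariety $T\subset X$ set
$$
\mu(G):=\frac{c_1(G)\cdot H^{k-1}}{r\deg T}
\qtq{and, if $k\geq 2$,}
\delta(G):=r^2\mu(G)^2-2r\,\frac{\ch_2(G)\cdot H^{k-2}}{\deg T}.
$$
Thus $\mu(G(1))=\mu(G)+1$ and $\delta(G(1))=\delta(G)$.
If $c_1(G)$ is proportional to $H$, then
$\delta(G)=\Delta(G)\cdot H^{k-2}/\deg T$, where
$\Delta=2rc_2-(r-1)c_1^2$ is the usual discriminant.
Stability always means $\mu$-stability.
For a reflexive sheaf $F$ on $X$, let $F_D$ be the reflexive hull of $F|_D$.
If $F$ is locally free then $\delta(F_D)=\delta(F)$.

\begin{say}[Earlier results]\label{known.say}
The following are closest to our problem.
\begin{enumerate}
\item \cite{bog}, \cite[Thm.5.2]{lan} If $F$ is stable and reflexive
and $m>\Delta(F)\cdot H^{n-2}+1$, then $F_D$ is stable for every smooth
$D\in|mH|$.
\item Every line bundle on $D$ extends to $X$ if $n\geq 4$
\cite[Sec.3.1]{laz}. The same holds for $n=3$ if $K_X+mH$ is base point free
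and $D$ is very general \cite{rav-sri}.
\item In higher rank there are extension criteria that assume the vanishing
of groups like $H^2\bigl(D,\send(E)(-jD)\bigr)$ for all $j>0$;
see \cite{fuj}.
\item On surfaces in $\p^3$, stable bundles of rank 2 with small $c_2$ are
studied in \cite{mes-sim} for quintics, and the smallest discriminant
is determined in \cite{sch-sun}. Stronger forms of Bogomolov's inequality
hold in any rank on hypersurfaces in $\p^n$ \cite{kos}. For line bundles on
surfaces in threefolds that satisfy the Bayer--Macr\`{\i}--Toda conjecture,
see \cite{fey-tho}.
\end{enumerate}
\end{say}

Our main result applies to every $X$ and every rank. As in
(\ref{known.say}.1), the bound on $m$ is linear in the discriminant.

\begin{thm}\label{main.thm}
Let $X$ be a smooth, complex, projective variety of dimension $n\geq 3$ and
$H$ a very ample divisor. There is a constant $c=c(X,H,r)$, bounded by a
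polynomial in $r$, with the following property.

Let $N\geq 1$, $m\geq cN$ and let $D\in |mH|$ be smooth.
If $n=3$, assume that $D$ contains no curve of degree $<cN$.
Let $E$ be a semistable reflexive sheaf of rank $r$ on $D$ with
$\delta(E)\leq N$. Then
\begin{enumerate}
\item there is a semistable reflexive sheaf $F$ on $X$, unique up to
isomorphism, such that $F_D\cong E$ and $\delta(F)\leq 2N$,
\item $\delta(E)\leq \delta(F)\leq \delta(E)+cN^2/m$, and
\item $F$ is stable iff $E$ is stable.
\end{enumerate}
\end{thm}

For $n=3$ the assumption on $D$ is a Zariski open condition. It holds for
general $D$ since, by (\ref{known.say}.2), every curve on a very general $D$
has degree divisible by $m$. Thus curves of low degree are the only
obstruction to extending $E$. They do obstruct, already for line bundles, and
the linear bound on $m$ has the optimal order; see (\ref{sharp.rem}).

\begin{cor}\label{bij.cor}
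In the setting of Theorem \ref{main.thm}, assume that $N$ is an integer and
$m>c\,(H^n)^2N^2$. Then $F\mapsto F_D$ is a bijection between the
sets of isomorphism classes
$$
\left\{\begin{array}{c}\mbox{stable reflexive sheaves on $X$}\\
\mbox{of rank $r$ with $\delta\leq N$}\end{array}\right\}
\longrightarrow
\left\{\begin{array}{c}\mbox{stable reflexive sheaves on $D$}\\
\mbox{of rank $r$ with $\delta\leq N$}\end{array}\right\}.
$$
\end{cor}

In particular, the right hand side does not depend on $D$ or on $m$.
One consequence is that the second Chern classes of stable bundles on surfaces
of high degree have long gaps (\ref{P3.say}).
The bijection also respects the holonomy groups of \cite{bk-hol}.

\begin{thm}\label{hol.thm}
Let $X,H,c$ be as in Theorem \ref{main.thm}, $N\geq 1$ and $m\geq cN$.
Let $F$ be a stable reflexive sheaf of rank $r$ on $X$ with
$\det F\cong\o_X$ and $\delta(F)\leq 2N$. Then $F_D$ has the same holonomy
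group as $F$ for every smooth $D\in|mH|$.
\end{thm}

The bound of \cite{bal-par} for this problem, as recalled in \cite{bk-rest},
grows like $r^{r^2}$. Ours is polynomial in $r$, but it does not cover
surfaces $X$.

The difficulty in Theorem \ref{main.thm} is to find sections of $E(t)$ when
$t$ is a small fraction of $m$. Once there are enough of them, $E$ is
described by a matrix whose entries have low degree, and this matrix lifts to
$X$. Since $K_D$ is close to $mH$, Riemann--Roch gives such sections only if
we control the higher cohomology very precisely. This is done by the following
Clifford-type inequality, whose error term is independent of $m$.

\begin{thm}\label{cliff.thm}
Let $S$ be a smooth, complex, projective surface and $H$ a very ample divisor.
Set $d:=(H^2)$, $\kappa:=(K_S\cdot H)/d$ and choose an integer $b\geq 0$ such
that $|bH-K_S|$ is base point free.
Let $G$ be a semistable bundle of rank $r$ on a smooth curve $C\in |mH|$. Then
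$$
h^0(C,G)\leq \tfrac{rd}{2}\bigl(\mu(G)-\tfrac{\kappa}{2}\bigr)^2+c_0r^2
\qtq{where}
c_0:=\tfrac d2\bigl(\tfrac{\kappa^2}{4}+d^2+(b+3)^2\bigr).
$$
\end{thm}

For $G=\o_C(j)^{\oplus r}$ and $0\leq j<m$, the two sides differ by an amount
bounded independently of $j$ and $m$.
Inequalities of this type for plane curves and for curves on K3 surfaces are
proved in \cite{fey-li} by wall-crossing; our proof is an elementary convexity
argument. The idea of feeding a Clifford-type inequality into Riemann--Roch on
a surface is used in \cite{li} to improve Bogomolov's inequality.

The bound in (\ref{known.say}.1) does not involve the rank explicitly, and
flat bundles of any rank extend from $D$ to $X$. This suggests the following.

\begin{ques}\label{main.ques}
Can the constant $c$ in Theorem \ref{main.thm} be chosen independently of $r$?
\end{ques}

\subsection*{Proof of the Theorems}{\ }

We start on curves, then find sections on $D$, and finally pass to $X$.

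\begin{say}[Proof of Theorem \ref{cliff.thm}]\label{pf.cliff}
Set $f(x):=\frac d2(x-\frac{\kappa}2)^2$ and
$\phi(G):=h^0(G)-rf(\mu(G))$. We prove that $\phi(G)\leq c_0r^2$ by induction
on $r$.
The Serre dual $G^{\vee}:=G^*\otimes K_C$ is semistable of slope
$m+\kappa-\mu(G)$, and
$$
\chi(G)=rmd\bigl(\mu(G)-\tfrac{m+\kappa}2\bigr)
=rf\bigl(\mu(G)\bigr)-rf\bigl(\mu(G^{\vee})\bigr).
$$
Hence $\phi(G)=\phi(G^{\vee})$.

Assume first that $G$ is not generically generated by global sections.
Its sections generate a subsheaf of rank $s<r$. Every Harder--Narasimhan
factor of this subsheaf has slope $y\in[0,\mu(G)]$, thus
$f(y)\leq f(\mu(G))+f(0)$. By induction,
$h^0(G)\leq s\bigl(f(\mu(G))+f(0)\bigr)+c_0s^2$, so
$$
\phi(G)\leq rf(0)+c_0(r-1)^2.
\eqno{(\ref{pf.cliff}.1)}
$$
The same inequality holds if $G^{\vee}$ is not generically generated.

Assume now that both $G$ and $G^{\vee}$ are generically generated.
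Let $a<0$ be the largest integer such that $G(a)$ is not generically
generated and $a'>0$ the smallest integer such that $G^{\vee}(-a')$ is not
generically generated. Write $\phi_j:=\phi(G(j))$. Then $\phi_a$ and
$\phi_{a'}$ satisfy the bound (\ref{pf.cliff}.1).
We show that $j\mapsto\phi_j$ is almost convex between $a$ and $a'$.

Two general sections $x,y\in H^0(S,\o_S(1))$ vanish simultaneously on a set
$\Pi$ of $d$ distinct points, disjoint from $C$. The Koszul sequence
$$
0\to G(j-1)\to G(j)^{\oplus 2}\to G(j+1)\to 0
$$
is exact. Set $Q_j:=H^0(G(j+1))/(x,y)H^0(G(j))$. Since the second difference
of $f$ is $d$, we get that
$$
\psi_j:=\phi_{j+1}-2\phi_j+\phi_{j-1}=\dim Q_j-rd\geq -rd.
$$
We claim that
$$
\psi_j\geq 0\qtq{for} a+d-1\leq j\leq a'-b-3.
\eqno{(\ref{pf.cliff}.2)}
$$
For such $j$, both $G(j+2-d)$ and
$G^*(m-2-j)=G^{\vee}(-2-j-b)\otimes\o_C(bH-K_S)$ are generically generated.
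Choose sections $s_1,\dots,s_r$ of the first and $u_1,\dots,u_r$ of the second
that are bases at the generic point.
By Kodaira vanishing, for $i<m$ every $v\in H^0(C,\o_C(i))$ has a unique
lifting $[v]\in H^0(S,\o_S(i))$.
The matrix $M:=\bigl([u_i(s_l)]\bigr)$ has entries of degree $m-d$ and
$\det M\neq 0$. We may assume that $\det M$ does not vanish at any point of
$\Pi$. Consider the map
$$
\lambda: H^0\bigl(C,G(j+1)\bigr)\to H^0\bigl(\Pi,\o_{\Pi}(m-1)\bigr)^{\oplus r},
\qquad s\mapsto \bigl([u_i(s)]|_{\Pi}\bigr)_{i=1,\dots,r}.
$$
If $s'\in H^0(G(j))$ then $[u_i(xs')]=x[u_i(s')]$ by uniqueness, and similarly
for $y$. Thus $\lambda$ factors through $Q_j$.
If $g_1,\dots,g_r\in H^0(S,\o_S(d-1))$ then
$\lambda(\sum g_ls_l)=M\cdot(g_l)|_{\Pi}$.
Forms of degree $d-1$ take arbitrary values on $d$ points, so $\lambda$ is
surjective. Hence $\dim Q_j\geq rd$, proving (\ref{pf.cliff}.2).

Summation by parts gives
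$$
\phi_0=\frac{a'\phi_a-a\phi_{a'}}{a'-a}-\sum_{a<j<a'}\gamma_j\psi_j,
\qquad
\gamma_j:=\frac{(\min\{0,j\}-a)(a'-\max\{0,j\})}{a'-a}.
$$
Here $0\leq\gamma_j\leq\min\{j-a,a'-j\}$. By (\ref{pf.cliff}.2), if $\psi_j<0$
then $j-a\leq d-2$ or $a'-j\leq b+2$. Therefore
$$
\phi_0\leq rf(0)+c_0(r-1)^2+\tfrac{rd}2\bigl(d^2+(b+3)^2\bigr)
=c_0\bigl((r-1)^2+r\bigr)\leq c_0r^2. \qed
$$
\end{say}

\begin{say}[Notation and standard facts]\label{not.say}
From now on $n\geq 3$, $d:=(H^n)$, $N\geq 1$ and $m\geq cN$.
The constants implied by $O(\ )$ are bounded by polynomials in $r$ that depend
only on $(X,H)$. They do not depend on $c$, which is chosen last, larger than
finitely many such constants.

Let $X=X_n\supset\cdots\supset X_1$ be a flag of linear sections,
$\dim X_k=k$, and set $D_k:=D\cap X_{k+1}$. In each argument the flag is
general with respect to $D$ and to the finitely many sheaves involved. Write
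$$
Y:=X_3,\quad S:=X_2,\quad B:=X_1,\qquad Z:=D_2\subset Y,\quad C:=D_1\subset S.
$$
Let $P_k$ be the Hilbert polynomial of $X_k$ and $\kappa_k:=\mu(K_{X_k})$.
Then $P_k(x)-P_k(x-1)=P_{k-1}(x)$ and
$$
P_k(x)=\tfrac{d}{k!}\bigl(x-\tfrac{\kappa_k}{2}\bigr)^k+
(\mbox{terms of degree $\leq k-2$}).
\eqno{(\ref{not.say}.1)}
$$

The {\it slopes} of a torsion free sheaf are the slopes of its
Harder--Narasimhan factors, each repeated according to the rank of the factor.
Let $G$ be a torsion free (resp.\ reflexive) sheaf of rank $s$ on $X$ or on
$D$. Its restrictions to the $X_k$ or $D_k$ are again torsion free
(resp.\ reflexive) \cite[1.1.14]{huy-leh}.
If $G$ is semistable, then consecutive slopes of these restrictions differ by
at most 1 by the Grauert--M\"ulich theorem \cite[3.1.2]{huy-leh}. In
particular they are within $s$ of $\mu(G)$. Reflexive tensor products of
semistable sheaves are semistable \cite[3.1.4]{huy-leh}.

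Let $G$ be semistable of rank $s$ on a smooth $T\subset X$ of dimension
$k\geq2$ and set $\xi:=c_1(G)-s\mu(G)H$.
The Hodge index theorem and Bogomolov's inequality
$\Delta(G)\cdot H^{k-2}\geq 0$ \cite[7.3.1]{huy-leh} give
$$
0\leq \frac{-\xi^2\cdot H^{k-2}}{\deg T}=
\delta(G)-\frac{\Delta(G)\cdot H^{k-2}}{\deg T}\leq\delta(G).
\eqno{(\ref{not.say}.2)}
$$
If $G$ is semistable on $X$ or on $D$, take $T=S$ or $T=Z$ accordingly and let
$P_T$ be its Hilbert polynomial. Riemann--Roch says that
$$
\begin{array}{rcl}
sP_T\bigl(j+\mu(G)\bigr)-\chi\bigl(T,G(j)\bigr)&=&
\frac{1}{2s}\delta(G)\deg T+\frac12\bigl(\xi\cdot K_X\cdot T\bigr)\\[1ex]
&=&\Bigl(\frac{1}{2s}\delta(G)+O\bigl(\sqrt{\delta(G)}\bigr)\Bigr)\deg T.
\end{array}
\eqno{(\ref{not.say}.3)}
$$
The second line follows from (\ref{not.say}.2) and the Cauchy--Schwarz
inequality, applied to the primitive classes $\xi$ and $K_X-\kappa_nH$ on $T$.

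We also use the Lefschetz theorems \cite[Sec.3.1]{laz}. If $T$ is a smooth
ample divisor on a smooth, projective variety $T'$ and $\dim T\geq 2$, then
$\pi_1(T)\cong\pi_1(T')$ and $\pic T'\to\pic T$ is injective. The latter map
is bijective if $\dim T\geq 3$. Thus, for $k\geq 3$, every divisor on $D_k$
has degree divisible by $m$.
\end{say}

\begin{lem}\label{upper.lem}
Let $G$ be a semistable, torsion free sheaf on $D$ of rank $s\leq r$ and slope
$\alpha=O(1)$. Then, for $1\leq k\leq n-1$ and $t\geq 0$,
$$
h^0\bigl(D_k,G(t)\bigr)\leq sP_{k+1}(t+\alpha)+O\bigl((t+1)^{k-1}\bigr).
$$
Moreover, $\sum_{t\leq 0}h^0\bigl(D_k,G(t)\bigr)=O(1)$.
\end{lem}

Proof. The second claim follows from the case $t=0$ of the first, since
$h^0(D_k,G(t))$ is nondecreasing in $t$ and vanishes for $t<-\alpha-s$.

Let $\alpha_i$ be the slopes of $G|_C$. Apply Theorem \ref{cliff.thm} to the
Harder--Narasimhan factors. Since $K_S=(K_X+(n-2)H)|_S$, the constant $c_0$ can
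be chosen to depend only on $(X,H)$. We get
$$
h^0\bigl(C,G(t)\bigr)\leq \sum_i P_2(t+\alpha_i)+O(1)=
sP_2(t+\alpha)+\tfrac d2\sum_i(\alpha_i-\alpha)^2+O(1).
$$
This settles $k=1$. The other cases follow by induction from
$h^0(D_k,G(t))\leq\sum_{j\leq t}h^0(D_{k-1},G(j))$. \qed
\medskip

If the discriminant is small, then this upper bound is almost attained.

\begin{prop}\label{lower.prop}
Let $E$ be a semistable reflexive sheaf of rank $r$ and slope $\mu\in[-1,1]$
on $D$ with $\delta(E)\leq N$. Then
$$
h^0\bigl(D,E(t)\bigr)\geq rP_n(t+\mu)-O\bigl(Nm^{n-2}\bigr)
\qtq{for} 0\leq t\leq m.
$$
\end{prop}

Proof. Set $q_k(t):=h^0(D_k,E(t))-h^1(D_k,E(t))$. We begin with the surface $Z$.
Its Hilbert polynomial is $P_3(x)-P_3(x-m)$, so by (\ref{not.say}.3)
$$
\chi\bigl(Z,E(t)\bigr)=rP_3(t+\mu)-rP_3(t+\mu-m)+O(Nm).
$$
The sheaf $E':=E^*\otimes\o_D\bigl(K_X+(n-3)H\bigr)$ is semistable of slope
$\kappa_3-\mu$. For $0\leq t\leq m$, Serre duality, (\ref{upper.lem}) and
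(\ref{not.say}.1) show that
$$
\begin{array}{rcl}
h^2\bigl(Z,E(t)\bigr)=h^0\bigl(Z,E'(m-t)\bigr)&\leq&
rP_3(m-t+\kappa_3-\mu)+O(m)\\[.5ex]
&=&-rP_3(t+\mu-m)+O(m).
\end{array}
$$
Subtracting, we obtain
$$
q_2(t)\geq rP_3(t+\mu)-O(Nm)\qtq{for}0\leq t\leq m.
\eqno{(\ref{lower.prop}.1)}
$$
If $n=3$ then $Z=D$ and we are done.

Let $n\geq 4$. From (\ref{lower.prop}.1) and (\ref{upper.lem}) we get
$h^1(Z,E)=O(Nm)$. Since
$h^1(Z,E(t-1))\leq h^1(Z,E(t))+h^0(C,E(t))$, this implies that
$q_2(t)\geq -O(Nm)$ for all $t<0$.
Set $R_k(t):=rP_k(t+\mu)$ for $t\geq 0$ and $R_k(t):=0$ for $t<0$.
We have proved the case $k=2$ of
$$
q_k(t)\geq R_{k+1}(t)-O\bigl(Nm^{k-1}\bigr)\qtq{for}|t|\leq m.
\eqno{(\ref{lower.prop}.2)}
$$
For $k\geq 3$, the first six terms of the cohomology sequence of
$$
0\to E(t-1)|_{D_k}\to E(t)|_{D_k}\to E(t)|_{D_{k-1}}\to 0
$$
give $q_k(t)-q_k(t-1)\geq q_{k-1}(t)$. Furthermore, $q_k(-m)=0$ by
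(\ref{van.lem}). Thus $q_k(t)\geq\sum_{-m<j\leq t}q_{k-1}(j)$ and
(\ref{lower.prop}.2) follows by induction. Now take $k=n-1$. \qed
\medskip

The next lemma is a variant of Mumford's method of deducing vanishing theorems
from Bogomolov's inequality.

\begin{lem}\label{van.lem}
For $E$ as in (\ref{lower.prop}) and $3\leq k\leq n-1$ we have
$$
H^0\bigl(D_k,E(-m)\bigr)=H^1\bigl(D_k,E(-m)\bigr)=0.
$$
\end{lem}

Proof. The slopes $\alpha_1\geq\cdots\geq\alpha_r$ of $E|_{D_k}$ are $O(1)$.
We may thus assume that $m>\alpha_1+2$, which takes care of $H^0$.
Consider an extension
$$
0\to E|_{D_k}\to G\to \o_{D_k}(m)\to 0.
$$
Then $G$ is reflexive. Let $\nu_0\geq\cdots\geq\nu_r$ be its slopes.
The Harder--Narasimhan polygon of an extension lies below that of the direct
sum, that is,
$$
\nu_0+\cdots+\nu_i\leq m+\alpha_1+\cdots+\alpha_i,
$$
with equality for $i=r$.

Assume that $\nu_0\leq m-\frac1d$. Then $(\nu_0,\dots,\nu_r)$ is majorized by
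$(m-\frac1d,\alpha_1+\frac1d,\alpha_2,\dots,\alpha_r)$. By (\ref{not.say}.2),
the Harder--Narasimhan factors of $G$ have $\delta\geq 0$. Therefore
$$
m^2+r\mu^2-\tfrac1r\delta(E)=\frac{2\ch_2(G)\cdot H^{k-2}}{\deg D_k}
\leq\sum_i\nu_i^2\leq\bigl(m-\tfrac1d\bigr)^2+O(1).
$$
This gives $m=O(N)$, which is impossible for large $c$.

Hence $\nu_0>m-\frac1d$ and $\nu_1<\alpha_1+\frac1d<\nu_0$. The maximal
destabilizing subsheaf of $G$ is then a line bundle, and it has a nonzero map
to $\o_{D_k}(m)$. The zero divisor of this map has degree $md(m-\nu_0)<m$.
This degree is divisible by $m$, so the divisor is empty and the extension
splits. \qed

\begin{prop}\label{gen.prop}
Let $D$ be as in Theorem \ref{main.thm}, $E$ as in (\ref{lower.prop}) and
$t:=\lfloor\frac{m-1}{2r+2}\rfloor$. Then $E(t)$ is generated by global
sections outside a subset of codimension $\geq 2$ in $D$.
\end{prop}

Proof. Let $E_0\subset E$ be the image of $H^0(D,E(t))\otimes\o_D(-t)$ and
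$\alpha_1,\dots,\alpha_s\leq\mu$ its slopes. Set
$$
\epsilon_i:=\min\{\mu-\alpha_i,1\}\ \mbox{ for $i\leq s$}\qtq{and}
\epsilon_i:=1\ \mbox{ for $s<i\leq r$.}
$$
We apply (\ref{upper.lem}) to the Harder--Narasimhan factors of $E_0$.
A factor of slope $<\mu-1$ is first replaced by its twist whose slope lies in
$(\mu-2,\mu-1]$; this does not decrease the number of sections. Since
$P_n(t+\mu-1)\geq -O(1)$, we can also add the terms with $i>s$. Thus
$$
\begin{array}{rcl}
h^0\bigl(D,E(t)\bigr)=h^0\bigl(D,E_0(t)\bigr)&\leq&
\sum_{i=1}^r P_n(t+\mu-\epsilon_i)+O(m^{n-2})\\[1ex]
&=&rP_n(t+\mu)-\frac{d\,t^{n-1}}{(n-1)!}\sum_{i=1}^r\epsilon_i+O(m^{n-2}).
\end{array}
$$
Comparing with (\ref{lower.prop}) and using $m=O(t)$, we get
$\sum\epsilon_i=O(N/m)$. For large $c$ this sum is less than 1. Hence $s=r$ and
$\epsilon_i=\mu-\alpha_i$ for every $i$. The divisorial part of $E/E_0$ then
has degree $md\sum\epsilon_i=O(N)$, which is less than $cN$ for large $c$.

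There are no nonzero effective divisors of degree $<cN$ on $D$. For $n=3$ this
is our assumption, and for $n\geq 4$ all degrees are divisible by $m$. \qed

\begin{say}[Proof of Theorem \ref{main.thm}]\label{pf.main}
After twisting, we may assume that $\mu:=\mu(E)\in[0,1)$. Take $t$ as in
(\ref{gen.prop}) and set
$$
V:=H^0\bigl(D,E(t)\bigr)\qtq{and} W:=H^0\bigl(D,E^*(t)\bigr).
$$
By (\ref{gen.prop}), applied to $E$ and to $E^*$, there is an open set
$D^0\subset D$, with complement of codimension $\geq 2$, on which $E$ is
locally free, $V$ generates $E(t)$ and $W$ generates $E^*(t)$.

First we construct $F$. By Kodaira vanishing,
$H^0(X,\o_X(i))\cong H^0(D,\o_D(i))$ for $i<m$. Hence the composite
$V\otimes\o_D(-t)\to E\to W^*\otimes\o_D(t)$ lifts to a map
$$
\Phi:V\otimes\o_X(-t)\to W^*\otimes\o_X(t).
$$
The minors of $\Phi$ of size $r+1$ vanish on $D$ and have degree $2(r+1)t<m$.
So they vanish on $X$. On the other hand, $\Phi$ has rank $r$ at every point of
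$D^0$. Thus $\Phi$ has constant rank $r$ in a neighborhood of $D^0$. There its
image is a subbundle, whose restriction to $D^0$ is $E|_{D^0}$.
Let $F$ be the reflexive hull of the image of $\Phi$. Then $F_D\cong E$.

If $F'\subset F$ is a saturated subsheaf, then $F'|_D$ is a subsheaf of $E$
with the same rank and slope. So $F$ is semistable, and it is stable if $E$ is.
By construction $V$ injects into $H^0(X,F(t))$, hence (\ref{lower.prop}) gives
$$
h^0\bigl(X,F(t)\bigr)\geq rP_n(t+\mu)-O\bigl(Nm^{n-2}\bigr).
\eqno{(\ref{pf.main}.1)}
$$

Next we bound $\delta(F)$. By (\ref{not.say}.3), the number
$e:=rP_2(j+\mu)-\chi(S,F(j))$ is independent of $j$. We claim that
$e\leq O(N)$; for this we may assume that $e\geq 0$.
Since $h^0\leq\chi+h^1$, (\ref{surf.lem}) shows that
$$
h^0\bigl(S,F(j)\bigr)\leq rP_2(j+\mu)-\min\{e,j\}+O(1)\qtq{for}j\geq 0.
$$
Restricting step by step from $X$ to $S$ gives
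$$
h^0\bigl(X,F(t)\bigr)\leq\sum_{j\leq t}\binom{t-j+n-3}{n-3}h^0\bigl(S,F(j)\bigr).
$$
The terms with $j<0$ contribute $O(m^{n-3})$, since the slopes of $F|_B$ are
$O(1)$. The binomial coefficients with
$\frac t2\leq j\leq t$ add up to at least $(t/2)^{n-2}/(n-2)!$. Therefore
$$
h^0\bigl(X,F(t)\bigr)\leq rP_n(t+\mu)
-\frac{(t/2)^{n-2}}{(n-2)!}\min\bigl\{e,\tfrac t2\bigr\}+O\bigl(m^{n-2}\bigr).
$$
Together with (\ref{pf.main}.1) this gives $\min\{e,\frac t2\}=O(N)$.
For large $c$ the minimum cannot be $\frac t2$, and the claim follows.

The sheaf $F|_Z$ is a subsheaf of the vector bundle $E|_Z$ of some finite
colength $\ell$. Thus $\ch_2(E|_Z)=\ch_2(F|_Z)+\ell$, that is,
$$
\delta(F)-\delta(E)=\frac{2r\ell}{md}.
\eqno{(\ref{pf.main}.2)}
$$
For $j\ll 0$ we have $\ell=h^1(Z,F(j)|_Z)$, and $H^1(Y,F(j))=0$ since $F|_Y$ is
reflexive. Moreover $h^2(Y,F(i-1))\leq h^2(Y,F(i))+h^1(S,F(i))$ for every $i$.
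So, using (\ref{surf.lem}) again,
$$
\ell\leq h^2\bigl(Y,F(j-m)\bigr)\leq\sum_{i\in\z}h^1\bigl(S,F(i)\bigr)=O(N^2).
\eqno{(\ref{pf.main}.3)}
$$
This proves (\ref{main.thm}.2), and $\delta(F)\leq 2N$ since $m\geq cN$.
By (\ref{not.say}.2), $\Delta(F)\cdot H^{n-2}\leq 2dN$. Thus
(\ref{known.say}.1) shows that $E$ is stable if $F$ is, which completes
(\ref{main.thm}.3).

It remains to prove uniqueness. Let $F_1,F_2$ both satisfy
(\ref{main.thm}.1). Then $\shom(F_1,F_2)$ is reflexive and semistable of slope 0.
Since $c_1(F_1)$ and $c_1(F_2)$ both restrict to $c_1(E)=r\mu H+\xi$, we find that
$$
\delta\bigl(\shom(F_1,F_2)\bigr)=
r^2\Bigl(\delta(F_1)+\delta(F_2)+\frac{2\,\xi^2\cdot H^{n-3}}{\deg D}\Bigr)
\leq r^2\bigl(\delta(F_1)+\delta(F_2)\bigr).
\eqno{(\ref{pf.main}.4)}
$$
The same holds for all four sheaves $\shom(F_i,F_j)$. By (\ref{lift.lem}), an
isomorphism $(F_1)_D\cong(F_2)_D$ and its inverse lift to $X$, and the liftings
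are inverse to each other. \qed
\end{say}

\begin{lem}\label{surf.lem}
Let $G$ be a semistable reflexive sheaf on $X$ of rank $s\leq r^4$ and slope
$\alpha\in[-1,1]$. Set $e:=sP_2(\alpha)-\chi(S,G)$. Then
$$
h^1\bigl(S,G(j)\bigr)\leq\max\bigl\{0,\ e-|j|+O(1)\bigr\}\qtq{for every}j\in\z.
$$
\end{lem}

Proof. We follow \cite[Lect.14]{mum}. The slopes of $G|_B$ and of
$(G^*\otimes K_S)|_B$ are $O(1)$, so both bundles are $j_0$-regular for some
positive $j_0=O(1)$. For $|j|\leq j_0$, the numbers
$$
h^0\bigl(S,G(j)\bigr)\leq\sum_{i\leq j}h^0\bigl(B,G(i)\bigr)\qtq{and}
h^2\bigl(S,G(j)\bigr)\leq\sum_{i>j}h^1\bigl(B,G(i)\bigr)
$$
are $O(1)$. Hence, by (\ref{not.say}.3), $h^1(S,G(j))\leq e+O(1)$ in this range.

For $j\geq j_0$, the map $H^1(S,G(j-1))\to H^1(S,G(j))$ is surjective.
If it is also injective, then $H^0(S,G(j))\to H^0(B,G(j))$ is surjective.
By the regularity of $G|_B$, the same is then true for all larger $j$. In this
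case $h^1(S,G(j))$ stays constant from this point on, hence it is 0.
Thus $h^1(S,G(j))$ strictly decreases for $j\geq j_0$ until it reaches 0.
For $j\leq -j_0$, apply this argument to $G^*\otimes K_S$ and use Serre
duality. \qed

\begin{lem}\label{lift.lem}
Let $G$ be a semistable reflexive sheaf on $X$ of slope 0 and rank $\leq r^4$
with $\delta(G)=O(N)$. Then $H^0(X,G)\to H^0(D,G_D)$ is bijective for every
smooth $D\in|mH|$.
\end{lem}

Proof. Let $U\subset X$ be the open set where $G$ is locally free and
$U_k:=U\cap X_k$. Then $X_k\setminus U_k$ has codimension $\geq 3$ in $X_k$;
in particular $U_2=S$.
We have $H^0(X,G)=H^0(U,G)$ and $H^0(D,G_D)=H^0(D\cap U,G)$. Since
$H^0(X,G(-m))=0$, it is enough to show that
$$
H^1\bigl(U_k,G(-j)\bigr)=0\qtq{for}j\geq m,\ 2\leq k\leq n.
$$
For $k=2$ this follows from (\ref{surf.lem}) and (\ref{not.say}.3).
For $k\geq 3$, induction shows that
$H^1(U_k,G(-j-1))\to H^1(U_k,G(-j))$ is surjective for $j\geq m$. So we may
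assume that $j\gg 1$.

Write the dual of $G|_{X_k}$ as a quotient of a vector bundle and dualize.
We get an exact sequence $0\to G|_{X_k}\to L\to Q\to 0$ where $L$ is locally
free and $Q$ is locally free on $U_k$. For $j\gg1$, both
$$
H^0\bigl(U_k,Q(-j)\bigr)=H^0\bigl(X_k,Q^{**}(-j)\bigr)\qtq{and}
H^1\bigl(U_k,L(-j)\bigr)=H^1\bigl(X_k,L(-j)\bigr)
$$
vanish, hence so does $H^1(U_k,G(-j))$. \qed

\begin{say}[Proof of Corollary \ref{bij.cor}]
Let $F$ be stable with $\delta(F)\leq N$. Then $F_D$ is stable by
(\ref{known.say}.1). The equality (\ref{pf.main}.2) holds for any reflexive $F$
and $E=F_D$, so $\delta(F_D)\leq N$. Thus the map is defined, and it is
injective by (\ref{main.thm}.1).
Given a stable $E$ with $\delta(E)\leq N$, Theorem \ref{main.thm} gives a stable
$F$ with $F_D\cong E$ and $\delta(F)<N+d^{-2}$. Since $d^2\delta(F)$ is an
integer, $\delta(F)\leq N$. \qed
\end{say}

\begin{say}[Proof of Theorem \ref{hol.thm}]
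The sheaf $F_D$ is stable by (\ref{known.say}.1).
Let $U\subset X$ be the open set where $F$ is locally free and pick
$x\in D\cap U$.
We use the following description, given by \cite[Thm.20]{bk-hol} and the
Narasimhan--Seshadri theorem. The group $\G:=\hol_x(F)\subset SL(F_x)$ is the
Zariski closure of the unitary monodromy of $F$ on a very general complete
intersection curve of high degree through $x$. It is reductive and $F|_U$ comes
from a principal $\G$-bundle. For every representation of $\G$, the sections of
the associated bundle correspond to the invariant vectors.

The same applies to $\G':=\hol_x(F_D)$. Sections of tensor powers of $F$
restrict to $D$, hence $\G'\subset\G$. Let $\g'\subset\g$ be the Lie algebras.

First we show that $[\g,\g]\subset\g'$. The computation (\ref{pf.main}.4) gives
that $\send(F)$ and $\send(\send(F))$ have $\delta=O(N)$. By (\ref{lift.lem}),
the actions of $\G$ and of $\G'$ on $\operatorname{End}(F_x)$ have the same
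commutant, hence the same invariant subspaces. In particular, $\g'$ is
$\G$-invariant and the identity component $\G'^{\circ}$ acts trivially on
$\g/\g'$.

We may assume that $\g\neq\g'$. Let $A$ be a direct summand of $\send(F)$ that
corresponds to $\g/\g'$. On semistable sheaves of slope 0, the function
$\delta/\rank$ is additive and nonnegative, so $\delta(A)=O(N)$.
The sheaf $A_D$ is given by a representation of
$\pi_1(D\cap U)=\pi_1(D)=\pi_1(X)$ with finite image. Let $A'$ be the
corresponding flat bundle on $X$. Its rational Chern classes vanish, so
(\ref{lift.lem}) applies to the sheaves of homomorphisms between $A$ and $A'$.
As in (\ref{pf.main}), we conclude that $A\cong A'$.
Thus $\G$ acts on $\g/\g'$ through a finite group, and $[\g,\g]\subset\g'$.

It follows that $\G^{\circ}/\G'^{\circ}$ is a torus.
The quotient $\G/\G^{\circ}$ gives a connected \'etale cover of $U$, which
extends to an \'etale cover $\tilde X\to X$. The preimage $\tilde D$ of $D$ is
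ample, hence connected. This says that $\G'\to\G/\G^{\circ}$ is surjective.

Finally, let $\theta$ be a character of $\G^{\circ}/\G'^{\circ}$. Some power
$\theta^l$, $l>0$, is trivial on $\G'\cap\G^{\circ}$. So the line bundle on
$\tilde X$ associated to $\theta^l$ is trivial on $\tilde D$. By the Lefschetz
theorem it is trivial on $\tilde X$. A trivialization gives a nonzero invariant
vector in the representation of $\G$ induced from $\theta^l$.
Hence $\theta^l=1$, and so $\theta=1$. Therefore $\G^{\circ}=\G'^{\circ}$ and
$\G=\G'$. \qed
\end{say}

\subsection*{Remarks on Theorem \ref{main.thm} and Question \ref{main.ques}}{\ }

Let us see what the results say in the simplest case.

\begin{say}[Surfaces in $\p^3$]\label{P3.say}
Let $D\subset\p^3$ be a smooth surface of degree $m\geq c$ with $\pic D=\z H$.
Let $E$ be a stable bundle of rank $r$ on $D$ with $c_1(E)=0$ and
$c_2(E)\leq m^2/(2rc)$. Apply Theorem \ref{main.thm} with
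$N=\max\{1,2rc_2(E)/m\}$. Then the integer $k:=c_2(F)$ satisfies
$$
km-2rck^2\leq c_2(E)\leq km.
$$
So the possible values of $c_2(E)$ cluster just below the multiples of $m$.
The gaps between the clusters persist until $c_2(E)$ has order $m^{3/2}$.

The known results about sheaves on $\p^3$ can also be moved to $D$.
Take $r=2$ and $c_1=-H$. By \cite{har}, a stable reflexive sheaf $F$ of this
type has $c_2\geq 1$, and $h^2(F(j))=c_3\leq c_2^2$ for $j\ll0$. Those with
$c_2=1$ are the sheaves
$$
F_p:=\operatorname{coker}\bigl[\o_{\p^3}(-2)\to\o_{\p^3}(-1)^{\oplus 3}\bigr]
$$
given by the equations of a point $p\in\p^3$. Now use (\ref{bij.cor}) with
$N=7$ and (\ref{pf.main}.2--3). For $m\gg1$, the stable bundles of this type
on $D$ with $c_2<2m-4$ are exactly the $(F_p)_D$. They have $c_2=m-1$ if
$p\in D$ and $c_2=m$ if $p\notin D$. The extremal case $c_2=m-1$ is
treated in \cite{sch-sun}. This example also shows that the extension $F$ of a
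vector bundle need not be locally free.
\end{say}

\begin{rem}\label{sharp.rem}
(1) The assumption on curves is needed. Let $n=3$ and let $\Gamma\subset D$ be
an integral curve of degree $g<m$. By adjunction,
$(\Gamma^2)\geq -2-(K_X\cdot\Gamma)-mg$, so $\delta(\o_D(\Gamma))=O(g)$.
This line bundle does not extend to $X$, since its degree is not divisible
by $m$.

(2) The bound $m\geq cN$ cannot be replaced by a sublinear one.
Let $D=(f=0)\subset\p^n$ have degree $m$ and $\pic D=\z H$. Take general forms
$g_1,g_2$ of degree $m$ and $z$ of degree 1. Let $F_1,F_2$ be the cokernels of
$$
(g_1,g_2,z),\ (g_1+f,g_2,z):\quad
\o_{\p^n}(-m)\to\o_{\p^n}^{\oplus 2}\oplus\o_{\p^n}(1-m).
$$
These are reflexive of rank 2 with $c_1=H$ and $\delta=4m-1$, and they have the
same restriction $E$ to $D$, which is reflexive. All three sheaves are stable
since their twists by $\o(-1)$ have no sections. However, $F_1$ and $F_2$ have
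different singular loci. Thus uniqueness fails for $N=4m$.

(3) If $\det E$ extends to $X$, which is automatic for $n\geq 4$, one can use
$\Delta$ instead of $\delta$. Indeed, after tensoring $E$ with a line bundle
from $X$, its first Chern class comes from a fixed set of representatives of
$NS(X)/rNS(X)$. Then $\delta(E)=\Delta(E)\cdot H^{n-3}/\deg D+O(1)$ by
(\ref{not.say}.2).
\end{rem}

In our proof the rank enters in an essential way when we lift the matrix
$\Phi$, since its minors of size $r+1$ must have degree less than $m$.
In particular, the method says nothing when $r>m$. A positive answer to
Question \ref{main.ques} would therefore need a different construction of $F$.

\end{document}
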